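\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[top=1.3in, bottom=1.5in, left=1.3in, right=1.3in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\XX}{\mathcal X}
\newcommand{\HH}{\mathcal H}
\newcommand{\dd}{\mathfrak d}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Tr}{\operatorname{Tr}}
\title{Szpiro's small points conjecture with absolute constants\\ for Galois Belyi curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\small Conjectures of Szpiro, Par\v{s}in and Frey predict that the Arakelov invariants of a semi-stable curve over a number field are bounded linearly in the logarithms of the discriminant of the field and of the conductor of the curve. We prove such bounds for all Galois Belyi curves, with explicit constants which depend neither on the genus nor on the field. More generally, we prove them for all Galois covers of a fixed curve with a fixed branch locus. The main tool is a $p$-adic inequality, which bounds the different of a finite group action on a semi-stable curve by the absolute different of the ground field, however large the group is. Its proof uses $p$-adic Hodge theory.
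\end{abstract}

\section{Introduction}\label{sec:intro}

Consider a curve $X$ of genus $g\geq 2$ which has semi-stable reduction over a number field $K$. Szpiro's small points conjecture \cite{Sz1,Sz2} asks for an algebraic point of $X$ whose height is controlled by $K$, $g$ and the bad reduction of $X$. Javanpeykar and von K\"anel \cite{JK} proved it for cyclic covers of prime degree of the projective line, by bounding the Belyi degree of these curves. Over complex function fields much more is true. There the bounds are linear in the analogues of the logarithmic discriminant and conductor, and the constants are absolute. Par\v{s}in \cite{Pa} conjectured an inequality of this strength for arithmetic surfaces. We discuss these uniform conjectures in Section \ref{sec:conj}.

In this paper we prove them for Galois Belyi curves, that is, for curves which are geometrically Galois covers of $\PP^1$ branched over three points. Examples are the Fermat curves, the Hurwitz curves and the modular curves $X(N)$. By Belyi's theorem, every curve over $\bar\QQ$ is dominated by a Galois Belyi curve. Write $\rho$ for the logarithm of the root discriminant of $K$. If $X$ is a Galois Belyi curve, then Theorem \ref{thm:belyi} provides infinitely many algebraic points $x$ with
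$$h(x)\leq 3\rho+48,$$
and it gives
$$e(X)\leq 4(g-1)(3\rho+48),\qquad h_F(X)\leq g(3\rho+48).$$
Here $h$ is the Arakelov height, $e(X)$ is the self-intersection of the dualizing sheaf and $h_F(X)$ is the Faltings height. These bounds are a special case of Theorem \ref{thm:main}, which applies to every curve. It has an additive term which depends on the Belyi degree of a quotient orbifold $X/G$, but not on $G$. We also obtain a criterion for good reduction, see Proposition \ref{prop:good}.

We should say plainly what is not proved here. We do not establish the uniform conjectures for all curves. Moreover, each genus contains only finitely many Galois Belyi curves, so that our results have no application to the effective Mordell problem. Their content is the uniformity in $g$ and $K$. This aspect of the conjectures is left open by the recently announced effective height bounds which we describe in Section \ref{sec:conj}.

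We now outline the proof. Let $T:X\to\PP^1$ be a Galois Belyi map with group $G$. The height of a point $x$ is the sum, over all places, of the logarithmic norms of the tangent vector $\partial/\partial T$ at $x$. If $T(x)$ is a suitable root of unity, then the infinite places contribute at most $\log 4$. At a place above a prime $p$, a maximum principle reduces us to bounding the order $Q$ to which $dT$ vanishes above the generic point of $\PP^1$ modulo $p$. The classical estimate for differents, used by Javanpeykar \cite{Ja}, bounds $Q$ by the $p$-adic valuation of the order of $G$. We prove instead that
\begin{equation}\label{eq:intro}
Q\leq v(\dd)+v(\pi)+\frac{1}{p-1}.
\end{equation}
Here $v(p)=1$, while $\dd$ is the absolute different and $\pi$ is a uniformizer of the completion of $K$. The group has disappeared from the right hand side. The first two terms add up, over all places, to the discriminant and the conductor.

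To obtain (\ref{eq:intro}) we lift a generic point of $X$ to Fontaine's square-zero thickening \cite{Fo1,Fo2}. The action of $G$ on the integral model forces the Kummer class of $T$ to be trivial modulo a power of $p$ which grows with $Q$, and Tate's method of traces \cite{Ta} limits this power. Finally, we use (\ref{eq:intro}) in a refined form to show that large unramified primes do not contribute at all.

Sections \ref{sec:conj} and \ref{sec:results} contain the conjectures and our results. The local inequality is proved in Section \ref{sec:local}, and the unramified places are treated in Section \ref{sec:unram}. Section \ref{sec:tangent} estimates the norms of $\partial/\partial T$, and Section \ref{sec:proofs} deduces the theorems.

Curves are smooth, projective and geometrically connected. For a number field $K$, we write $D_K$ for the absolute value of its discriminant and $N_{\mathfrak p}$ for the norm of a finite place $\mathfrak p$. On $p$-adic fields we normalize the valuation by $v(p)=1$ and we put $|\cdot|=p^{-v(\cdot)}$.

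\section{Uniform height conjectures}\label{sec:conj}

We begin with the invariants, and then we turn to the conjectures and to earlier work. Let $X$ be a curve of genus $g\geq 2$ with semi-stable reduction over the ring of integers of a number field $K$, and let $S$ be its set of places of bad reduction. Put
\begin{equation}\label{def:para}
\rho=\frac{\log D_K}{[K:\QQ]},\qquad \nu=\frac{1}{[K:\QQ]}\sum_{\mathfrak p\in S}\log N_{\mathfrak p}.
\end{equation}

For a finite extension $L$ of $K$, let $\omega$ be the relative dualizing sheaf of the minimal regular model of $X_L$, equipped with the Arakelov metric \cite{Fa1}. For $x\in X(L)$ we set
$$h(x)=\frac{(\omega,x)}{[L:\QQ]},\qquad e(X)=\frac{(\omega,\omega)}{[L:\QQ]},\qquad h_F(X)=\frac{\widehat{\deg}\det H^0(\omega)}{[L:\QQ]}.$$
In the last formula the metric comes from the hermitian form $\frac i2\int\alpha\wedge\bar\alpha$, so that $h_F(X)$ is the stable Faltings height of the Jacobian. Further, let $\Delta(X)=[K:\QQ]^{-1}\sum\delta_{\mathfrak p}\log N_{\mathfrak p}$, where $\delta_{\mathfrak p}$ counts the nodes of the geometric fiber at $\mathfrak p$ of the minimal regular model. These normalizations agree with \cite{JK}.

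For a non-isotrivial semi-stable family over a complex curve of genus $q$, with $s$ singular fibers, one has $\omega^2\leq(2g-2)(2q-2+s)$ by \cite{Vo}, and the degree of the Hodge bundle is at most $\frac g2(2q-2+s)$ by \cite{De}. The arithmetic counterpart of $2q-2+s$ is $\rho+\nu$. This suggests the following statement.

\vspace{0.3cm}
\noindent{\bf Conjecture $(u)$.}
\emph{There is an absolute constant $c$ such that, for all $K$ and $X$ as above, some $x\in X(\bar K)$ satisfies $h(x)\leq c(\rho+\nu+1)$, and such that $e(X)$ and $h_F(X)$ are at most $cg(\rho+\nu+1)$.}
\vspace{0.3cm}

This is the most uniform reading of the conjectures of Szpiro \cite{Sz1,Sz2} and Frey \cite{Fr}, whose own formulations allow further dependence on $g$. Par\v{s}in's conjecture \cite{Pa} is modelled on the Bogomolov--Miyaoka--Yau inequality. Several variants are in use, see \cite{Mo2}, and we take the following one.

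\vspace{0.3cm}
\noindent{\bf Conjecture $(P)$.}
\emph{There are absolute constants $c_1,c_2,c_3$ such that all $K$ and $X$ as above satisfy $e(X)\leq c_1\Delta(X)+c_2(2g-2)\rho+c_3g$.}
\vspace{0.3cm}

If $K\neq\QQ$, then $\rho\geq\frac12\log 3$ and the last term can be absorbed in the second one.

Two effective results have been announced recently. Alp\"oge and an anonymous collaborator announced a height bound for rational points on plane curves which is linear in the height of the curve, see \cite[Section 2.1]{As}. A preprint of OpenAI claims an effective form of Vojta's conjecture for points of bounded degree, see \cite[Section 1]{Me}. We know these works only through the cited accounts, and we do not use them. The second one should yield Szpiro's conjecture when $g$ and $[K:\QQ]$ are fixed. However, the constants in the first result grow with the degree of the curve, and the second result concerns a fixed variety and fields of bounded degree. In the form in which they are described, they give neither Conjecture $(u)$ nor Conjecture $(P)$ for a family of unbounded genus.

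The earlier work closest to ours is the following. Javanpeykar \cite[Corollary 1.5.1]{Ja} bounded the Arakelov invariants of Galois Belyi curves by a polynomial in $g$. K\"uhn \cite{Ku} bounded $e(X)$, for covers of a fixed curve, in terms of local contributions which have to be read off from a regular model. These contributions were evaluated for certain modular curves and Fermat curves, see \cite{Ku,CM}. For a general Galois cover the regular model at the primes dividing the order of the group is not known, and our argument does not require it.

\section{Statements of results}\label{sec:results}

Throughout this section, $X$ is a curve of genus $g\geq2$ with semi-stable reduction over the ring of integers of a number field $K$, and $\rho,\nu$ are as in (\ref{def:para}).

Consider the pairs $(G,\beta)$, where $G$ is a subgroup of $\Aut(X_{\bar K})$ and $\beta:X_{\bar K}/G\to\PP^1$ is a finite morphism such that the composite
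\begin{equation}\label{def:T}
T:X_{\bar K}\longrightarrow X_{\bar K}/G\stackrel{\beta}{\longrightarrow}\PP^1
\end{equation}
is unramified outside $0,1,\infty$. We call the least degree of such a $\beta$ the \emph{quotient Belyi degree} of $X$. It is at most the Belyi degree, and it equals $1$ exactly for Galois Belyi curves. Neither $G$ nor $\beta$ is assumed to be defined over $K$.

\begin{theorem}\label{thm:main}
Let $n$ be the quotient Belyi degree of $X$, and put
$$\Theta=\rho+\min(\nu,\rho+38n^2)+\log(1+\rho)+2n+8.$$
Then infinitely many $x\in X(\bar K)$ satisfy $h(x)\leq\Theta$. Moreover
$$e(X)\leq 4(g-1)\Theta,\qquad h_F(X)\leq g\Theta,\qquad \Delta(X)\leq 12g\Theta+18g.$$
\end{theorem}

By \cite[Lemma 4.4]{JK}, these points have N\'eron--Tate height at most $2g(g-1)\Theta$.

Fix a curve $Y$ over $\bar\QQ$ and a finite subset $\Lambda$ of $Y(\bar\QQ)$. By Belyi's theorem \cite{Be}, some Belyi map on $Y$ sends $\Lambda$ into $\{0,1,\infty\}$. Hence $n$ is bounded on the set of all Galois covers of $Y$ which are unramified outside $\Lambda$. Theorem \ref{thm:main} therefore proves the inequalities of Conjectures $(u)$ and $(P)$ for all these covers, and only the additive constants depend on $(Y,\Lambda)$. For $n=1$ it takes the following form.

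\begin{theorem}\label{thm:belyi}
Conjectures $(u)$ and $(P)$ hold for Galois Belyi curves. More precisely, if $X$ is such a curve, then infinitely many $x\in X(\bar K)$ satisfy $h(x)\leq3\rho+48$, and
$$e(X)\leq4(g-1)(3\rho+48),\qquad h_F(X)\leq g(3\rho+48).$$
\end{theorem}

The next proposition explains why the conductor is absent from these bounds.

\begin{proposition}\label{prop:good}
Suppose that $X$ is a Galois Belyi curve. Then $X$ has good reduction at every place of $K$ which is unramified over a prime $p>37$.
\end{proposition}

Raynaud \cite{Ra} proved a criterion of this type for groups whose order is exactly divisible by $p$. His hypothesis concerns the ramification of a field of definition of the cover. We assume semi-stability instead, and we need no hypothesis on the group.

The order of growth $g\rho$ in Theorem \ref{thm:belyi} cannot be lowered. For a prime $p\geq5$, the curve $y^2+y=x^p$ is a Galois Belyi curve with good reduction everywhere over $\QQ(\zeta_p,4^{1/p},\sqrt{\zeta_p-1})$. This field has $\rho=O(\log p)$, and the Faltings height of the curve is asymptotic to $\frac g4\log p$, see \cite{Wi2}. We have not tried to optimize the numerical constants.

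\section{Group actions and the absolute different}\label{sec:local}

The aim of this section is Theorem \ref{thm:local}, which is the precise form of (\ref{eq:intro}). We first set up the local notation and record two elementary estimates.

Let $k=\bar{\mathbb F}_p$ and let $E$ be a finite extension of $W(k)[1/p]$, with ring of integers $\OO$ and uniformizer $\pi$. If $f$ is the Eisenstein polynomial of $\pi$, then $\dd=f'(\pi)$ generates the absolute different. Let $\CC_p$ be the completion of $\bar E$. Let $X$ be a curve over $E$ of genus at least two whose minimal regular model $\XX$ is semi-stable, and let $G$ be a subgroup of $\Aut(X_{\bar E})$. The automorphism scheme of the stable model is finite and unramified over the strictly henselian ring $\OO$, by \cite[Theorem 1.11]{DM}. Thus all elements of $G$ are defined over $E$, and $G$ acts on $\XX$ over $\OO$. We put $Y=X/G$.

A point $\xi$ of $X$ with values in a complete extension of $E$ has a center on the special fiber of $\XX$. \'Etale locally at the center, either $\XX$ is smooth with a coordinate $u$, or $\XX$ is given by $uu'=\pi$. The dualizing sheaf is generated by $\omega_0=du$ in the first case, and by $\omega_0=du/u$ in the second. The norm of a tangent vector $\partial$ at $\xi$ is $\|\partial\|=|\omega_0(\partial)|$. We put $m(\xi)=0$ in the first case and $m(\xi)=\min(v(u(\xi)),v(u'(\xi)))$ in the second. Then
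\begin{equation}\label{eq:m}
2m(\xi)\leq v(\pi),\qquad\textnormal{and $m(\xi)=0$ if $X$ has good reduction.}
\end{equation}

A \emph{type 2 point} $\eta$ of a curve over $\CC_p$ is an absolute value on its function field which extends that of $\CC_p$ and whose residue field is transcendental over $k$. The completion is denoted by $\HH(\eta)$. A \emph{parameter} at $\eta$ is a function $t$ with $|t|=1$ whose residue is not a $p$-th power. We allow rational functions, and also coordinates on a disc or an annulus which contains $\eta$.

We shall use the stability theorem \cite[Section 5.3.2]{BGR}: every finite extension of the completion of $\CC_p(t)$ for the Gauss norm has degree equal to its residue degree. It shows that $\HH(\eta)$ is finite and unramified over this completion when $t$ is a parameter. Hence
\begin{equation}\label{eq:der}
|d\varphi/dt|\leq|\varphi|\qquad\textnormal{for all }\varphi\in\HH(\eta).
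\end{equation}
In particular, any two parameters $t,t'$ at $\eta$ satisfy $|dt'/dt|=1$.

Now let $\xi$ be a type 2 point of $X$, let $\eta$ be its image in $Y$ and let $t$ be a parameter at $\eta$. We define
$$Q_G(\xi)=v\bigl((dt/\omega_0)(\xi)\bigr).$$
This number does not depend on the choice of $t$ or $\omega_0$. It is a variant of the different function of Cohen, Temkin and Trushin \cite{CTT}. Part (ii) of the following lemma is a version of Lenstra's bound in \cite{Ja}.

\begin{lemma}\label{lem:easy}
Let $\xi$, $\eta$ and $t$ be as above.
\begin{itemize}
\item[(i)] If the stabilizer of $\xi$ in $G$ has order prime to $p$, then $t$ is a parameter at $\xi$ and $Q_G(\xi)\leq0$.
\item[(ii)] Let $T\in\CC_p(Y)$ have degree $n$, and suppose that $\eta$ induces the Gauss norm on $\CC_p(T)$. Then $|dt/dT|\leq n_p$ at $\eta$, where $n_p$ is the largest power of $p$ not exceeding $n$.
\end{itemize}
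\end{lemma}
\begin{proof}
In (i), the extension $\HH(\xi)/\HH(\eta)$ has degree prime to $p$. Its residue extension is therefore separable, and $t$ is a parameter at $\xi$. Then (\ref{eq:der}) gives $|\omega_0/dt|\leq1$.

For (ii), let $F$ be the maximal unramified extension of the completion of $\CC_p(T)$ inside $\HH(\eta)$. The degree $q=[\HH(\eta):F]$ is a power of $p$ with $q\leq n$. The residue extension is purely inseparable of degree $q$, and the residue of $t$ generates it. So $1,t,\dots,t^{q-1}$ is an orthonormal basis over $F$. The minimal polynomial $P$ of $t$ thus has integral coefficients, and it satisfies $|P'(t)|\geq|q|$. We differentiate $P(t)=0$ with respect to $T$ and apply (\ref{eq:der}) in $F$. This gives $|dt/dT|\leq|q|^{-1}=q$.
\end{proof}

\begin{theorem}\label{thm:local}
Every type 2 point $\xi$ of $X$ satisfies
$$Q_G(\xi)\leq v(\dd)+\frac1{p-1}+2m(\xi).$$
\end{theorem}

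The idea of lifting points to a square-zero thickening comes from Fontaine's treatment of abelian varieties \cite{Fo1,Fo2}. The link between Kummer classes and differentials is the one which underlies the work of Hyodo \cite{Hy} and Faltings \cite{Fa2}. For cyclic groups, related restrictions on extensions of local fields with imperfect residue field go back to Miki \cite{Mi}.

\begin{proof}[Proof of Theorem \ref{thm:local}]
Choose the parameter $t$ in $\bar E(Y)$. Put $F=\HH(\eta)$, let $C$ be a completed algebraic closure of $F$, and let $\Gamma$ be the absolute Galois group of $F$, acting on $C$. After embedding $\HH(\xi)$ into $C$ over $F$, we view $\xi$ as a point of $X(C)=\XX(\OO_C)$. Its image in $Y$ is rational over $F$. Hence
\begin{equation}\label{eq:orbit}
\sigma\xi\in G\xi\qquad\textnormal{for all }\sigma\in\Gamma.
\end{equation}

\emph{Step 1: the thickening.} We recall some standard facts from \cite{Fo2}. Choose compatible systems $\pi^\flat$, $t^\flat$, $\epsilon$ of $p$-power roots of $\pi$, $t$, $1$, where $\epsilon$ consists of primitive roots. They are elements of the tilt $\OO_C^\flat$. The kernel of Fontaine's surjection $W(\OO_C^\flat)\otimes_{W(k)}\OO\to\OO_C$ is generated by the non-zero-divisor $\varpi=\pi-[\pi^\flat]$. Let $A$ be the quotient of the source by $\varpi^2$. It is a square-zero extension of $\OO_C$ by the free module $\OO_C\varpi$. The group $\Gamma$ acts on $A$, and it fixes $\OO$ and $\varpi$. By Hensel's lemma, the inclusion $\bar E\subset C$ lifts uniquely to an $E$-algebra map $\bar E\to A[1/p]$, whose image is fixed by $\Gamma$.

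The kernel of $W(\OO_{\CC_p}^\flat)\to\OO_{\CC_p}$ is generated by $f([\pi^\flat])$, and also by $([\epsilon]-1)/([\epsilon^{1/p}]-1)$. In $A$ we have $f([\pi^\flat])=-\dd\varpi$. Therefore
\begin{equation}\label{eq:a}
[\epsilon]=1+a\varpi,\qquad\textnormal{with }a\in\CC_p\textnormal{ and }v(a)=v(\dd)+\frac1{p-1}.
\end{equation}

\emph{Step 2: lifting the point.} Choose $w\in\OO_C$ with $v(w)=m(\xi)$. The subring $A'=A+w^{-1}\OO_C\varpi$ of $A[1/p]$ is a square-zero extension of $\OO_C$, and it is stable under $\Gamma$. We claim that $\xi$ lifts to a point $\tilde\xi\in\XX(A')$. This is clear if the center is a smooth point. At a node it suffices to lift $u$ and $u'$ subject to $uu'=\pi$, because $\OO_C$ is strictly henselian and liftings extend along \'etale maps. We may assume that $v(u(\xi))=m(\xi)$. Arbitrary lifts $\tilde u,\tilde u'\in A$ satisfy $\tilde u\tilde u'-\pi=b\varpi$ with $b\in\OO_C$. Replacing $\tilde u'$ by $\tilde u'-u(\xi)^{-1}b\varpi$ proves the claim.

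Two lifts of $\xi$ to $A'$ differ by an $\OO_C$-linear map $\xi^*\Omega^1_{\XX/\OO}\to w^{-1}\OO_C\varpi$. At a node we have $du=u\omega_0$ and $du'=-u'\omega_0$. So in all cases $\xi^*\Omega^1_{\XX/\OO}$ is generated modulo torsion by $w\omega_0$. Any lift defines an $\bar E$-algebra map $\bar E(X)\to A[1/p]$, so that $t$ can be evaluated at it. It follows that the values of $t$ at two lifts differ by $y\varpi$, for some $y\in C$ with
\begin{equation}\label{eq:M}
|y|\leq M,\qquad\textnormal{where }M=|w|^{-2}\,|(dt/\omega_0)(\xi)|.
\end{equation}
By (\ref{eq:a}), the theorem asserts that $|a|\leq M$.

\emph{Step 3: the Kummer class.} Define $z\in C$ by $t(\tilde\xi)=[t^\flat](1+z\varpi)$. Let $\sigma\in\Gamma$, and use (\ref{eq:orbit}) to write $\sigma\xi=\gamma\xi$ with $\gamma\in G$. Since $G$ acts on $\XX$ over $\OO$, the point $\gamma^{-1}\sigma\tilde\xi$ is another lift of $\xi$ to $A'$. The function $t$ is $G$-invariant, so its value at this lift is $\sigma(t(\tilde\xi))$. Suppose that $\sigma t^\flat=\epsilon^ct^\flat$ with $c\in\{0,1\}$. Then $\sigma(t(\tilde\xi))=[t^\flat](1+(\sigma z+ca)\varpi)$, and (\ref{eq:M}) gives
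\begin{equation}\label{eq:cocycle}
|\sigma z-z+ca|\leq M.
\end{equation}

\emph{Step 4: traces.} Let $F_\infty$ be the completion of $F(t^{1/p^\infty})$. It is a finite extension of the completion of $\CC_p(t^{1/p^\infty})$, and thus it is a perfectoid field. The inequalities (\ref{eq:cocycle}) persist if we change $z$ by an element of absolute value at most $M$. So we may assume that $z$ lies in a finite Galois extension $F'$ of $F_\infty$. By almost purity for perfectoid fields \cite[Section 6.6]{GR}, the trace maps the maximal ideal of $F'$ onto that of $F_\infty$. Given $\kappa>1$, we therefore find $\alpha\in F'$ with $\Tr(\alpha)=1$ and $|\alpha|\leq\kappa$. Put $z'=\Tr(\alpha z)\in F_\infty$. Then $z'-z=\sum\tau(\alpha)(\tau z-z)$, where $\tau$ runs through the Galois group of $F'/F_\infty$. Hence (\ref{eq:cocycle}) with $c=0$ shows that $|z'-z|\leq\kappa M$.

The residue of $t$ is not a $p$-th power. Thus the elements $t^j$, with $j\in\ZZ[1/p]$ and $0\leq j<1$, form an orthonormal basis of $F_\infty$ over $F$, and there is $\sigma\in\Gamma$ with $\sigma t^\flat=\epsilon t^\flat$. For this $\sigma$, inequality (\ref{eq:cocycle}) gives $|\sigma z'-z'+a|\leq\kappa M$. But $\sigma$ multiplies each $t^j$ by a root of unity, so the coefficient of $t^0$ in $\sigma z'-z'+a$ is $a$. We conclude that $|a|\leq\kappa M$, and we let $\kappa$ tend to $1$.
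\end{proof}

We add two remarks. The proof is local on $\XX$. Applied to the action of $\mu_{p^j}$ on $\mathbb G_m$ over $W(k)[\zeta_{p^j}]$, it gives an equality. On the other hand, the theorem has no analogue for covers which are not Galois. For odd $p$ and $q=p^j\geq5$, the curve $y^2=x^q-x$ has good reduction over $W(k)$. Yet at the generic point of the circle $|x|=q^{1/(q-1)}$, the function $dy/(y\omega_0)$ has valuation $j-j/(2q-2)$, and this is unbounded.

\section{Unramified places}\label{sec:unram}

The sum of $\log p/(p-1)$ over the primes dividing the order of $G$ is not bounded. To obtain absolute constants, we have to remove this term at large unramified primes. We shall remove the term $2m(\xi)$ at the same time. We keep the notation of Section \ref{sec:local}, and we suppose in addition that $\beta:Y_{\bar E}\to\PP^1$ has degree $n$ and that the composite $T:X_{\bar E}\to\PP^1$ is unramified outside $0,1,\infty$.

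\begin{lemma}\label{lem:unram}
Suppose that $E=W(k)[1/p]$ and $p>37n^2$. Let $\xi$ be a type 2 point of $X$ which induces the Gauss norm on $\CC_p(T)$. Then $Q_G(\xi)\leq0$, and the extension $\HH(\xi)/\HH(\eta)$ is unramified.
\end{lemma}

The idea is that Theorem \ref{thm:local} makes $Q_G$ small, whereas the branch points have small degree over $E$, which forces positive values of $Q_G$ to be large.

\begin{proof}[Proof of Lemma \ref{lem:unram}]
Let $x$ be the center of $\xi$, and let $I$ be the stabilizer of $x$ in $G$.

\emph{Case 1: $x$ is a generic point of the special fiber.} Then $\xi$ restricts on $E(X)$ to a discrete valuation with uniformizer $p$. The residue fields of $E(X)$ and $E(Y)$ do not change when we extend scalars to $\CC_p$. So there is a parameter $t$ at $\eta$ which lies in $E(Y)$, and $Q_G(\xi)$ is an integer. By Theorem \ref{thm:local} it is at most $1/(p-1)$, and hence at most $0$. Here $\omega_0=du$ for a parameter $u$ at $\xi$, so that $|dt/du|=1$. Thus $t$ is a parameter at $\xi$, and $\HH(\xi)/\HH(\eta)$ is unramified.

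From now on $x$ is a closed point. Then $\xi$ lies in an open disc or annulus, so the residue fields of $\xi$ and $\eta$ have genus zero. Since $p>n$, the Galois closure of $\beta$ has degree prime to $p$. By Grothendieck's specialization theorem \cite[Expos\'e XIII]{SGA}, the map $\beta$ has good reduction. This means that $\eta$ is the generic point of the special fiber of a smooth model of $Y_{\CC_p}$, on which the points of $\beta^{-1}\{0,1,\infty\}$ have distinct reductions. Therefore $Y$ has genus zero, and $\beta^{-1}\{0,1,\infty\}$ has $n+2$ elements. Let $b_1,\dots,b_r$ be the branch points of $X\to Y$, with ramification indices $e_1,\dots,e_r$. They lie in distinct residue classes of $\eta$, they are permuted by $\operatorname{Gal}(\bar E/E)$, and $3\leq r\leq n+2$.

\emph{Case 2: $x$ is a smooth closed point.} We show that this case cannot occur. The completed local ring at $x$ is $\OO[[u]]$, and its ring of $I$-invariants is $\OO[[t]]$ with $t=\prod_{\gamma\in I}\gamma(u)$. The point $\eta$ is the generic point of a closed disc $D$, of some radius $R<1$, inside the open disc $|t|<1$ of $Y$. All residue classes of $\eta$ but one are contained in $D$. So $D$ contains at least $r-1$ of the points $b_i$, and these have mutual distance $R$. Any two of them are defined over an extension of $E$ of degree at most $r(r-1)$. Hence
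$$R\leq p^{-1/(r(r-1))}.$$
Put $\lambda=\sum_{b_i\in D}(1-1/e_i)$. The corresponding sum over all branch points exceeds $2$, because $X$ has genus at least two. Thus $\lambda>1$, and any such sum which exceeds $1$ is at least $7/6$.

The norm $N=\prod_{\gamma\in I}\gamma(dt/du)$ lies in $\OO[[t]]$, and it vanishes to order $|I|(1-1/e_i)$ at each $b_i\in D$. So $|N|\leq R^{|I|\lambda}$ at $\eta$. The factors of $N$ differ from each other by units, since $dt$ is invariant. It follows that $|dt/du|\leq R^\lambda$ at $\xi$. A parameter at $\eta$ is obtained by translating $t$ and dividing by a constant of absolute value $R$. Consequently
$$Q_G(\xi)\geq\frac{\lambda-1}{r(r-1)}\geq\frac1{6(n+2)(n+1)}\geq\frac1{36n^2}>\frac1{p-1}.$$
This contradicts Theorem \ref{thm:local}.

\emph{Case 3: $x$ is a node.} The completed local ring is $B=\OO[[u,u']]/(uu'-p)$. Let $I_0$ be the subgroup of $I$ which preserves both branches, and let $\ell$ be its order. Its index in $I$ is at most two. By Lemma \ref{lem:easy} (i), it suffices to prove that $p$ does not divide $\ell$. Suppose that it does.

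The function $t=\prod_{\gamma\in I_0}\gamma(u)$ is $u^\ell$ times a unit of $B$. It identifies the quotient of the annulus $0<v(u)<1$ by $I_0$ with the annulus $0<v(t)<\ell$. The function $\theta=(dt/t)/(du/u)$ lies in $B$, and it is congruent to $\ell$ modulo the maximal ideal. Write $\theta=\sum_{j\in\ZZ}c_ju^j$, so that $v(c_0)>0$, and put
$$\delta(s)=\min_j\,(v(c_j)+js),\qquad 0\leq s\leq1.$$
This function is continuous, concave and piecewise linear, and $\delta(0),\delta(1)$ are non-negative integers. For rational $0<s<1$, the number $\delta(s)$ is the value of $Q_{I_0}$ at the generic point of the circle $v(u)=s$. Theorem \ref{thm:local}, applied to the group $I_0$, gives
\begin{equation}\label{eq:delta}
\delta(s)\leq\frac1{p-1}+2\min(s,1-s).
\end{equation}
Hence $\delta(0)=\delta(1)=0$. Since $v(c_0)>0$, the function $\delta$ is not identically zero. So it is not linear, and $\theta$ has a zero on the annulus.

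The zeros of $\theta$ are the ramification points of $t$. One ramified fiber already accounts for at least $\ell/2$ zeros, counted with multiplicity. The number of zeros is the sum of the absolute values of the slopes of $\delta$ at $0$ and at $1$. Interchanging $u$ and $u'$ does not change $\theta$, so we may assume that the slope $\sigma_0$ at $0$ satisfies $\sigma_0\geq\ell/4\geq p/4$.

Let $s_1$ be the first break of $\delta$. Then $\ell s_1$ is the valuation of a branch value of $t$. There are at most $2r$ branch values, and they are permuted by $\operatorname{Gal}(\bar E/E)$. Thus $\ell s_1\geq1/(2r)$, and $\delta(s_1)=\sigma_0s_1\geq1/(8r)$. On the other hand $2s_1\leq8\delta(s_1)/p$, so (\ref{eq:delta}) gives $(1-8/p)\delta(s_1)\leq1/(p-1)$. Together these inequalities yield
$$8(n+2)\geq8r\geq\frac{(p-1)(p-8)}{p}>p-9.$$
This contradicts $p>37n^2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:good}]
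Take $n=1$, and let $E$ be the completion of the maximal unramified extension of $K$ at the given place. By Lemma \ref{lem:unram}, over the ring of integers of a sufficiently large finite extension of $E$, the normalization of $\PP^1$ in $X$ is \'etale above the generic point of the special fiber. By purity it is branched only along the disjoint sections $0,1,\infty$. It is then smooth by Abhyankar's lemma \cite[Expos\'e XIII, Section 5]{SGA}. So $X$ has potentially good reduction, and being semi-stable it has good reduction.
\end{proof}

\section{Norms of tangent vectors}\label{sec:tangent}

We now estimate the vector field $\partial=\partial/\partial T$ at algebraic points. The first lemma is a maximum principle, in the local setting of Section \ref{sec:unram} with $E$ arbitrary.

\begin{lemma}\label{lem:max}
Let $x\in X(\CC_p)$ satisfy $|T(x)|=|T(x)-1|=1$. Then $\|\partial(x)\|\leq n_p\,p^{Q_G(\xi)}$ for some type 2 point $\xi$ of $X$ which induces the Gauss norm on $\CC_p(T)$.
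\end{lemma}
\begin{proof}
Choose a semi-stable model of $X_{\CC_p}$ which dominates $\XX$ and on which $T$ extends to a morphism to $\PP^1$. Let $W$ be the preimage of $\PP^1_k\setminus\{0,1,\infty\}$ in its special fiber. The point $x$ reduces into $W$, and $\partial$ is regular on the tube of $W$. Multiply $\partial$ by a constant, so that the largest of its norms at the generic points of $W$ is $1$. Since $W$ is reduced, $\partial$ then extends along $W$ to a section of the pullback of $\omega^{-1}$. In particular $\|\partial(x)\|\leq1$, and the reduction $\bar\partial$ is non-zero.

Suppose that $\bar\partial$ vanishes on all components of $W$ on which $T$ is non-constant. The other components of $W$ are proper. As the special fiber is connected, every connected component of $W$ contains a component on which $T$ is non-constant. So there is a proper component $Z$ on which $\bar\partial$ is non-zero, and which meets a component on which $\bar\partial$ vanishes. Then $\omega^{-1}$ has positive degree on $Z$. This is impossible, because $\omega$ is nef on the special fiber of $\XX$.

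Thus $\|\partial(x)\|\leq\|\partial(\xi)\|$ for some $\xi$ which induces the Gauss norm on $\CC_p(T)$. For the original $\partial$ we have $\|\partial(\xi)\|=|\omega_0/dt|\,|dt/dT|$, and Lemma \ref{lem:easy} (ii) completes the proof.
\end{proof}

At the infinite places we use the usual energy argument for Green's functions. It needs only one embedded disc.

\begin{lemma}\label{lem:arch}
Let $X$ be a compact Riemann surface of genus $g\geq2$. Let $z$ be a coordinate which maps a neighborhood of $x\in X$ isomorphically onto the unit disc, with $z(x)=0$.
\begin{itemize}
\item[(i)] Any holomorphic form $\alpha$ on $X$ satisfies $|(\alpha/dz)(x)|^2\leq\frac i2\int_X\alpha\wedge\bar\alpha$.
\item[(ii)] The Arakelov norm of $\partial/\partial z$ at $x$ is at most $2$.
\end{itemize}
\end{lemma}
\begin{proof}
The Bergman kernel of the disc gives
$$|\alpha/dz|^2\leq\frac{1}{\pi(1-|z|^2)^{2}}\cdot\frac i2\int_X\alpha\wedge\bar\alpha,$$
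which implies (i). It also shows that the Arakelov measure $\mu$ has density at most $(g\pi)^{-1}(1-|z|^2)^{-2}$ on the disc. So for $0<R<1$ we have
$$N(R):=\int_0^R\mu(|z|<s)\,\frac{ds}s\leq-\frac1{2g}\log(1-R^2).$$

Let $\mathsf g$ be the logarithm of the Arakelov--Green function. The logarithm of the norm in (ii) is $\gamma=\lim_{y\to x}(\mathsf g(x,y)-\log|z(y)|)$. Let $\tau$ be the uniform probability measure on $|z|=R$, and put $U=\int\mathsf g(\cdot,y)\,d\tau(y)$. The Laplacian of $U$ is $2\pi(\tau-\mu)$, and $\int U\,d\mu=0$. Hence $\int U\,d\tau=-\frac1{2\pi}\int|\nabla U|^2\leq0$. Jensen's formula gives $U(x)=\log R+\gamma-N(R)$ and $\int U\,d\tau=U(x)-N(R)$. Therefore
$$\gamma\leq-\log R-\frac1g\log(1-R^2).$$
For $R^2=1/2$ the right hand side is at most $\log2$.
\end{proof}

We return to the situation of Theorem \ref{thm:main}, and we fix $T$ as in (\ref{def:T}) with $\deg\beta=n$. Let $\mathcal Z$ be the set of points $x\in X(\bar K)$ such that $T(x)$ is a root of unity whose order has at least two prime factors. This set is infinite, and $T(x)$ and $1-T(x)$ are units for all $x\in\mathcal Z$. Let $L$ be a finite extension of $K$ over which $T$ and $x$ are defined, and put
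$$\Phi(x)=\frac1{[L:\QQ]}\sum_p\sum_{\mathfrak q\mid p}[L_{\mathfrak q}:\QQ_p]\log\|\partial(x)\|_{\mathfrak q}.$$
By semi-stability, the norms may be computed on the model of $X$ over $K$.

\begin{lemma}\label{lem:finite}
Every $x\in\mathcal Z$ satisfies $\Phi(x)\leq\Theta-\log4$.
\end{lemma}
\begin{proof}
Let $\mathcal P$ be the set of finite places of $K$ which are ramified over $\QQ$ or which divide a prime $p\leq37n^2$. For a place $\mathfrak p$ above $p$, put $w_{\mathfrak p}=[K_{\mathfrak p}:\QQ_p]/[K:\QQ]$. We apply Lemma \ref{lem:max} at each place of $L$ above $\mathfrak p$, with $E$ the completion of the maximal unramified extension of $K_{\mathfrak p}$. We bound $Q_G$ by Lemma \ref{lem:unram} if $\mathfrak p\notin\mathcal P$, and by Theorem \ref{thm:local} and (\ref{eq:m}) otherwise. The terms $w_{\mathfrak p}v(\dd)\log p$ add up to $\rho$, and $w_{\mathfrak p}v(\pi)\log p=[K:\QQ]^{-1}\log N_{\mathfrak p}$. Hence
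\begin{equation}\label{eq:sum}
\Phi(x)\leq\rho+\sum_p\log n_p+\sum_{\mathfrak p\in\mathcal P\cap S}\frac{\log N_{\mathfrak p}}{[K:\QQ]}+\sum_{\mathfrak p\in\mathcal P}w_{\mathfrak p}\frac{\log p}{p-1}.
\end{equation}

From \cite{RS} we take the estimates $\sum_p\log n_p\leq1.04n$, $\sum_{p\leq y}\log p\leq1.02y$ and $\sum_{p\leq y}(\log p)/p\leq\log y$. The last one implies $\sum_{p\leq y}(\log p)/(p-1)\leq\log y+1$.

The second sum in (\ref{eq:sum}) is at most $\nu$. It is also at most $\rho+38n^2$, because ramified places divide the different. For the third sum, put $y=37n^2+\lceil\rho\rceil$. Ramified places have $v(\dd)\geq1/2$, so the sum of $w_{\mathfrak p}\log p$ over them is at most $2\rho$. Treating $p\leq y$ and $p>y$ separately, we bound the third sum by
$$\log y+1+\frac{2\rho}y\leq\log(1+\rho)+\log(38n^2)+3.$$
The lemma follows, since $1.04n+\log(38n^2)+3+\log4\leq2n+8$.
\end{proof}

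\section{Small points and Faltings heights}\label{sec:proofs}

It remains to add up the local estimates. We keep the notation of Lemma \ref{lem:finite}.

\begin{proof}[Proof of Theorem \ref{thm:main} and Theorem \ref{thm:belyi}]
Let $x\in\mathcal Z$ and $\zeta=T(x)$. For an embedding $\sigma:L\hookrightarrow\CC$ we put $R_\sigma(x)=\min(1,|1-\sigma\zeta|)$. Since $1-\zeta$ is a unit, we have
\begin{equation}\label{eq:R}
\frac1{[L:\QQ]}\sum_\sigma\log\frac1{R_\sigma(x)}=\frac1{[L:\QQ]}\sum_\sigma\log\max(1,|1-\sigma\zeta|)\leq\log2.
\end{equation}
The open disc of radius $R_\sigma(x)$ about $\sigma\zeta$ contains no branch point of $T$. Thus $z=(T-\sigma\zeta)/R_\sigma(x)$ is a coordinate as in Lemma \ref{lem:arch}, and $\|\partial(x)\|_\sigma\leq2/R_\sigma(x)$. We compute the degree of $x^*\omega$ by means of the section $dT$. Lemma \ref{lem:finite} and (\ref{eq:R}) then give
$$h(x)=\Phi(x)+\frac1{[L:\QQ]}\sum_\sigma\log\|\partial(x)\|_\sigma\leq\Theta.$$

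Zhang's theorem on successive minima \cite[Theorem 6.3]{Zh} implies that $e(X)/(4g-4)$ is at most any number which bounds $h$ on an infinite subset of $X(\bar K)$. Hence $e(X)\leq4(g-1)\Theta$.

To bound $h_F(X)$, we choose $x_1,\dots,x_g$ in the infinite set $\mathcal Z$ such that the linear forms $\alpha\mapsto(\alpha/dT)(x_j)$ on $H^0(X_{\bar K},\Omega^1)$ are independent. We enlarge $L$ so that these points are defined over it. The exterior product of the $g$ linear forms is a non-zero element of the dual of $\det H^0(X_L,\Omega^1)$. So $h_F(X)$ is the normalized sum of the logarithms of its norms at all places. The $j$-th linear form has norm at most $\|\partial(x_j)\|_{\mathfrak q}$ at a finite place $\mathfrak q$. At an embedding $\sigma$ it has norm at most $1/R_\sigma(x_j)$, by Lemma \ref{lem:arch} (i). Hadamard's inequality, Lemma \ref{lem:finite} and (\ref{eq:R}) now give
$$h_F(X)\leq\sum_{j=1}^g\bigl(\Phi(x_j)+\log2\bigr)\leq g\Theta.$$

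Finally, the Noether formula \cite{Fa1,Mo1} reads $12h_F(X)=e(X)+\Delta(X)+\delta_F-4g\log(2\pi)$, where $\delta_F$ is the average of Faltings' delta invariant over the complex embeddings of $K$. We have $e(X)\geq0$ by \cite[Theorem 5]{Fa1}, and $\delta_F>-2g\log(2\pi^4)$ by Wilms \cite{Wi1}. Therefore $\Delta(X)\leq12g\Theta+18g$, and Theorem \ref{thm:main} is proved.

If $n=1$, then $\Theta\leq2\rho+\log(1+\rho)+48\leq3\rho+48$. This gives Theorem \ref{thm:belyi}.
\end{proof}

\end{document}
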